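# Graphical Criteria for Testing Causal Models and Estimating Causal Effects with Continuous Variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine what i.i.d. data can reveal about a nonparametric causal model, for every acyclic graph $G$ with hidden variables and every division of the observed variables into discrete and continuous ones. The answer is governed by the *proxy graph* $G^*$, in which each continuous variable is treated as hidden and is observed only through a childless proxy. The weak closure of the model of $G$ is the model of $G^*$. No measurable test, at any sample size, has power against a distribution with a density in this closure, while a single finite-precision test detects every distribution outside it at an exponential rate. When all variables are continuous, a graph is therefore refutable if and only if its variables have no common ancestor, and two graphs are statistically indistinguishable if and only if the same sets of variables have a common ancestor. Equality constraints that are absent from $G^*$ cannot be tested even pointwise. For the effect of a discrete treatment we obtain a dichotomy. If the effect is identifiable in $G^*$, it has finite-sample confidence intervals of length $O_P(n^{-1/2})$. Otherwise no pointwise valid confidence interval shrinks to a point, and no estimator attains any rate of convergence, throughout the model, even under strong positivity.

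## 1 Introduction

A causal graph serves two statistical purposes. It restricts the distribution of the observed variables, so that it can be refuted, and it expresses causal effects through that distribution, so that they can be estimated. Either can fail as soon as one variable is continuous. Conditional independence cannot be tested (Shah and Peters, 2020; Sutherland, 2026), an instrument for a continuous treatment cannot be refuted (Pearl, 1995; Gunsilius, 2021), and adjustment for a continuous covariate admits no uniformly consistent estimator (Robins and Ritov, 1997).

Each of these results concerns one small graph. Boeken et al. (2026) give a general tool: a null hypothesis has a consistent finite-precision test with uniform error control exactly when it is weakly closed. They apply it to a single conditional independence. We compute the weak closure of every acyclic causal model, show that it also governs arbitrary measurable tests, and determine which causal effects admit statistical inference.

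The following graphs illustrate the possibilities. A bidirected edge denotes a hidden common cause.

$$X\leftarrow Z\to Y \tag{1}$$

$$Z\to X\to Y,\qquad X\leftrightarrow Y \tag{2}$$

$$X_1\to X_2\to X_3\to X_4,\qquad X_2\leftrightarrow X_4 \tag{3}$$

$$Z_1\to X\leftrightarrow Y\leftarrow Z_2 \tag{4}$$

$$X\to Y,\qquad X\leftarrow Z\to Y \tag{5}$$

$$X\to M\to Y,\qquad X\leftarrow Z\to Y \tag{6}$$

Graph (1) with $Z$ continuous and graph (2) with $X$ continuous have no testable implications. Graph (3) with $X_2$ continuous loses its equality constraints, but retains a testable inequality. Graph (4) is fully testable even if all its variables are continuous. In (5) and (6), with only $Z$ continuous, the effect of $X$ on $Y$ is identifiable. It can be estimated at rate $n^{-1/2}$ in (6) and at no rate in (5).

All of these statements follow from one operation on graphs. Section 3 treats testing, and Section 4 treats causal effects.

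### 1.1 Causal models

A *causal graph* $G$ is a finite directed acyclic graph whose vertices are divided into discrete vertices $D$, continuous vertices $C$ and hidden vertices $L$. The vertices in $V:=D\cup C$ are observed. Hidden vertices have no parents, which is no loss of generality (Evans, 2016). Every observed vertex has at least one hidden parent, which supplies its noise. Hidden vertices with a single child are not displayed.

The state space $\mathcal X_v$ is a finite set with at least two elements for $v\in D$, and is $[0,1]$ for $v\in C\cup L$. Let $\lambda_v$ be the uniform distribution on $\mathcal X_v$. For a set $T$ of vertices, $\mathcal X_T$ and $\lambda_T$ denote the products, and we put $\mathcal X:=\mathcal X_V$ and $\lambda:=\lambda_V$. Densities are taken with respect to $\lambda$. We write $Pf:=\int f\,dP$.

A *structural causal model* (SCM) $S$ on $G$ consists of independent uniform variables $(X_\ell)_{\ell\in L}$ and Borel equations $X_v=f_v(X_{\mathrm{pa}(v)})$ for $v\in V$. A uniform variable can be split into several independent ones, so the equations may also be randomised.

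The law of $X_V$ is $P_S$. For $A\subseteq D$ and $a\in\mathcal X_A$, its law after replacing the equations of $A$ by $X_A=a$ is $P_S^a$. We call this a *discrete intervention*; the case $A=\emptyset$ gives $P_S$. The *model* of $G$ is
$$\mathcal M(G):=\{P_S: S\text{ is an SCM on }G\},$$
and $\mathcal M_b(G)$ consists of its members with a bounded density.

### 1.2 The proxy graph

**Definition 1.** The *proxy graph* $G^*$ has the same vertices as $G$. It has an edge $w\to v$ if and only if $w\in D\cup L$ and $G$ contains a directed path from $w$ to $v$ whose interior vertices, if any, are all continuous.

Thus continuous vertices have no children in $G^*$. One obtains $G^*$ by declaring each continuous variable hidden, giving it an observed childless proxy, and projecting out the new hidden variables.

In an SCM on $G$ we can substitute the equations of the continuous variables into those of their children. Hence
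$$\text{every SCM on }G\text{ has the same laws }P_S^a\text{ as some SCM on }G^*, \tag{7}$$
simultaneously for all discrete interventions. In particular $\mathcal M(G)\subseteq\mathcal M(G^*)$.

We also use the graph $G^+$ that has the edges of both $G$ and $G^*$. It is acyclic and its proxy graph is again $G^*$, so $\mathcal M(G^+)=\mathcal M(G^*)$.

### 1.3 Related literature

Topological criteria for testability go back to Dembo and Peres (1994), and the finite-precision theory is due to Boeken et al. (2026). Larsson et al. (2026) and Ramdas (2026) give general criteria for fixed-sample and sequential tests. These criteria leave the task of computing the relevant closure for a given model.

For finite state spaces the model $\mathcal M(G)$ is well studied. It is closed and semialgebraic (Rosset et al., 2018). Its equality constraints, which include those of Verma and Pearl (1990), are the ones found by Tian and Pearl (2002), as shown by Evans (2018). Membership is characterised by a hierarchy of linear programs (Navascués and Wolfe, 2020).

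For continuous variables the closest results are those on graphs (1), (2) and (5) cited above. Our proofs build on several earlier ideas. Hiding information in the remote digits of a continuous variable is the idea of Shah and Peters (2020). Sutherland (2026) proves the pointwise impossibility result for graph (1) by oscillating bounded densities, and gives a Baire category version following Boeken et al. (2026). We use both devices. Our compactness argument combines the inflation of causal models (Navascués and Wolfe, 2020) with the link between graph limits and exchangeable arrays (Diaconis and Janson, 2008). That perfect correlation requires a common ancestor is due to Steudel and Ay (2015).

To our knowledge, the closure formula for general graphs and the resulting criteria are new.

## 2 Preliminaries on tests, digits and kernel systems

A *test* is a measurable map $\varphi_n:\mathcal X^n\to[0,1]$, giving the probability of rejection. Following Boeken et al. (2026), a *finite-precision test* (FP-test) has open acceptance and rejection regions and suspends judgement elsewhere. A *confidence set* $I_n$ is a closed subset of $\mathbb R$ that depends on the sample, with $\operatorname{dist}(\theta,I_n)$ measurable for every $\theta$.

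Let $(g_j)_{j\geq 1}$ be uniformly dense among the continuous maps $\mathcal X\to[0,1]$. The metric
$$d(P,Q):=\Big(\sum_j2^{-j}(Pg_j-Qg_j)^2\Big)^{1/2}$$
induces the weak topology. For the empirical measure $\hat P_n$, the variable $d(\hat P_n,P)$ has mean at most $n^{-1/2}$, and one observation changes it by at most $1/n$. McDiarmid's inequality gives, for every $P$, $s>0$ and $\alpha\in(0,1)$,
$$P^n\big(d(\hat P_n,P)\ge n^{-1/2}+s\big)\le e^{-2ns^2},\qquad \sum_nP^n\big(d(\hat P_n,P)\ge\tau_n\big)\le\alpha, \tag{8}$$
where $\tau_n:=\big(1+\sqrt{\log(2n^2/\alpha)}\big)/\sqrt n$.

We code the binary digits of a point of $[0,1]$ as signs $\pm1$. Under the uniform distribution they are independent and fair. A function or event has *depth $N$* if it depends on its $[0,1]$-valued arguments only through their first $N$ digits. The minimal nonempty events of depth $N$ in $\mathcal X$ are the *cells* of depth $N$.

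Let $[P]_N$ be the law that gives each such cell the same mass as $P$ and is uniform within cells. Then $[P]_N\to P$ weakly. If $P$ has a density, the convergence holds in total variation by the martingale convergence theorem.

**Lemma 1.**

a) Suppose $P_t$ and $P$ have densities bounded by a common constant and agree on events of depth $t$. Then $P_t^n\varphi\to P^n\varphi$ as $t\to\infty$, for every $n$ and every bounded measurable $\varphi$.

b) Suppose $P_t^n\to P^n$ setwise, $\theta_t\to\theta$, and $P_t^n(\theta_t\in I_n)\ge\beta$ for all $t$. Then $P^n(\theta\in I_n)\ge\beta$.

*Proof.* a) Let $M$ be the bound. If $\varphi'$ has depth $N\le t$, then $|P_t^n\varphi-P^n\varphi|\le2M^n\|\varphi-\varphi'\|_{L^1(\lambda^n)}$. Functions of finite depth are dense in $L^1(\lambda^n)$.

b) For every $\eta>0$, the event $\{\operatorname{dist}(\theta,I_n)\le\eta\}$ has $P_t^n$-probability at least $\beta$ for large $t$, and hence $P^n$-probability at least $\beta$. Let $\eta\downarrow0$. ∎

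A *kernel system* on a causal graph is a family $k=(k_v)_{v\in V}$ of bounded nonnegative Borel functions $k_v(x_v,x_{\mathrm{pa}(v)})$ with $\int k_v\,d\lambda_v=1$. It defines the SCM in which $X_v$ is drawn from the density $k_v$ given its parents. Under a discrete intervention, $X_{V\setminus A}$ has the density
$$\int\prod_{v\in V\setminus A}k_v\;d\lambda_L,\qquad\text{evaluated at }x_A=a. \tag{9}$$
We write $\|k-k'\|:=\max_v\sup|k_v-k_v'|$. By (9), $P_k^a$ is continuous in total variation with respect to this norm.

**Definition 2.** An SCM on $G$ is *regular* if it is given by a kernel system with values in $[1/2,2]$. A kernel system on $G$ is *simple* if it has finite depth and values in $(1/2,2)$. The closure of the simple systems under $\|\cdot\|$ is denoted by $\mathcal S$.

The space $\mathcal S$ is a complete metric space, and its members are regular. Regularity is a very strong form of positivity, so negative results for regular SCMs cannot be attributed to a lack of overlap.

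**Lemma 2.** Let $S$ be an SCM on $G^*$, let $N\in\mathbb N$ and let $\eta>0$. There is a kernel system $k$ on $G^*$ of finite depth, and of depth $N$ in its observed arguments, such that $d_{TV}(P_k^a,[P_S^a]_N)\le\eta$ for all discrete interventions.

*Proof.* Let $\tilde f_v$ be $f_v$ for $v\in D$, and the first $N$ digits of $f_v$ for $v\in C$. Draw the remaining digits of the continuous variables independently. Since continuous vertices have no children, this SCM has the laws $[P_S^a]_N$.

Each $\tilde f_v$ takes finitely many values. For each $v$ and each value of its discrete parents, change $\tilde f_v$ on a set of hidden values so that it has finite depth. These finitely many sets can be chosen to have total measure at most $\eta$. Off their union, no variable changes under any discrete intervention. Let $k_v$ be the normalised indicator of the value, or dyadic interval, selected by the modified $\tilde f_v$. ∎

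## 3 Main results

Let $G$ be any causal graph.

**Theorem 1.** For a distribution $Q$ on $\mathcal X$, the following are equivalent:

1. $Q\in\mathcal M(G^*)$;
2. $Q$ lies in the weak closure of $\mathcal M(G)$, or equivalently of $\mathcal M_b(G)$;
3. $[Q]_N\in\mathcal M(G^*)$ for every $N$.

If $Q$ has a density, these are also equivalent to:

4. for every $n$ and every test $\varphi_n$,
$$Q^n\varphi_n\le\sup_{P\in\mathcal M_b(G)}P^n\varphi_n.$$

**Theorem 2.** Consider the FP-test that accepts if $d(\hat P_n,\mathcal M(G^*))<\tau_n$ and rejects if $d(\hat P_n,\mathcal M(G^*))>\tau_n$. Under every $P\in\mathcal M(G^*)$, its probabilities of not accepting sum over $n$ to at most $\alpha$. Under every $Q\notin\mathcal M(G^*)$, its probability of not rejecting decays exponentially in $n$.

When all variables are continuous the criterion becomes purely combinatorial. Let $\mathcal K(G)$ be the family of subsets of $V$ whose members have a common ancestor in $G$. The ancestor may be hidden, and each vertex counts as its own ancestor.

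**Theorem 3.** Let $G$ and $H$ be causal graphs on the same observed variables, all continuous. The following are equivalent:

1. for every $Q\in\mathcal M_b(G)$, every $n$ and every test, $Q^n\varphi_n\le\sup_{P\in\mathcal M_b(H)}P^n\varphi_n$;
2. $\mathcal K(G)\subseteq\mathcal K(H)$.

Moreover, some test of $\mathcal M_b(H)$ has power exceeding its size at some distribution with a density if and only if $V\notin\mathcal K(H)$.

The next theorem concerns tests whose level is controlled only pointwise and asymptotically.

**Theorem 4.** Suppose that $\limsup_nP_S^n\varphi_n\le\alpha$ for every regular SCM $S$ on $G$, and let $\beta>\alpha$. Then the following holds for all sufficiently large $N$. Let $\pi$ be a polynomial in the probabilities of the cells of depth $N$ that does not vanish identically on $\mathcal M(G^*)$. There is a $Q\in\mathcal M(G^*)$ with a positive density of depth $N$ such that
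$$\pi(Q)\ne0\qquad\text{and}\qquad\limsup_nQ^n\varphi_n\le\beta .$$

For positive densities of depth $N$, conditional independences and Verma constraints are polynomial equations in the cell probabilities. So no constraint of this kind is consistently testable unless it already holds for the positive densities of finite depth in $\mathcal M(G^*)$. For Bayesian networks this gives a complete criterion.

**Corollary 5.** Suppose every hidden vertex of $G$ has a single child. The following are equivalent:

1. there is a consistent test of $\mathcal M(G)$ against its complement, among distributions with a bounded density;
2. there is a consistent FP-test of $\mathcal M(G)$ against its complement, among all distributions, with uniform error control under the null;
3. every d-separation between observed vertices of $G$ also holds in $G^*$.

The proofs are given in Section 3.1.

Clause 3 of Theorem 1 is a statement about finitely valued variables, so the discrete theory of Section 1.3 applies to it. Binning the continuous variables and then testing the constraints of $G$ is in general invalid. Binning and testing the constraints of $G^*$ is valid, and as the bins are refined it detects everything that any valid test can detect among distributions with a density.

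Mollifying the kernels in the proof shows that the supremum in clause 4 may be restricted to smooth positive densities. Clauses 1 and 4 are invariant under measure-preserving Borel isomorphisms of the state spaces. Their equivalence, and Theorem 3, therefore extend to continuous variables in any standard Borel space with an atomless reference probability measure, such as $\mathbb R^d$.

**Example 1.** In graph (1) with $Z$ continuous, the noise of $Z$ is a parent of all three variables in $G^*$. In graph (2) with $X$ continuous, $X$ and $Y$ share a hidden parent in $G^*$ and both have access to $Z$. In either case $\mathcal M(G^*)$ contains every distribution. Theorem 1 thus yields the theorem of Shah and Peters (2020) and the untestability of instruments, and Theorem 4 yields the impossibility theorem of Sutherland (2026).

In graph (3), let $X_2$ be continuous and the other variables binary. In $G^*$, the variables $(X_1,X_3,X_4)$ form the instrumental graph (2), and $X_2$ is a childless vertex with access to all three. Hence $Q\in\mathcal M(G^*)$ if and only if the law of $(X_1,X_3,X_4)$ lies in the binary instrumental model. By Pearl (1995) and Bonet (2001), this means
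$$\max_{x_3}\sum_{x_4}\max_{x_1}Q(x_3,x_4\mid x_1)\le1 .$$
This inequality is the entire testable content of the graph. The independence of $X_1$ and $X_3$ given $X_2$ and the Verma constraint are both lost.

In graph (4) with continuous variables, $G^*$ gives $X$ and $Y$ access to the noises of $Z_1$ and $Z_2$ respectively. In $G$ they can resample these noises given $Z_1$ and $Z_2$. Hence $\mathcal M(G)=\mathcal M(G^*)$, and every violation of the model is detectable.

### 3.1 Proofs

The proofs rest on two lemmas. The first shows that $G$ can imitate the additional edges of $G^*$. The second shows that taking limits produces nothing more.

#### 3.1.1 Simulating the proxy graph

**Lemma 3.** Let $k$ be a kernel system of depth $N$ on $G^+$.

a) There are kernel systems $k^{[t]}$ on $G$, for $t\ge N$, of finite depth and bounded uniformly in $t$, such that $P^a_{k^{[t]}}$ and $P^a_k$ agree on events of depth $t$ for all discrete interventions.

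b) Let $\bar k$ be a simple system of depth $N$ on $G$, and let $\varepsilon>0$. There is a $\delta>0$, not depending on $k$, such that if $\|k-\bar k\|\le\delta$, then the systems in a) can be chosen simple and with $\|k^{[t]}-\bar k\|\le\varepsilon$ for all $t$.

*Proof.* Write $k_v=\bar k_v+\phi_v$, taking $\bar k_v\equiv1$ in part a). Then $\int\phi_v\,d\lambda_v=0$.

Consider an edge $w\to v$ of $G^+$ that is not in $G$, so that $w\in D\cup L$. Encode $x_w$ by finitely many signs. If $w$ is hidden, use its first $N$ digits. If $w$ is discrete, use an injective code, and read unused sign patterns as a fixed value of $x_w$.

Then $\phi_v$ is a polynomial of degree at most one in each of the signs belonging to such edges into $v$. Its coefficients are signed averages of values of $\phi_v$. They are therefore functions of depth $N$ of $x_v$ and the parents of $v$ in $G$, they are bounded by $\|k-\bar k\|$, and they have $\lambda_v$-mean zero.

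For each such edge $w\to v$ and each of its signs $s(x_w)$, we build a *wire*. Choose a path
$$w\to c_1\to\dots\to c_m\to v$$
in $G$ with all $c_i\in C$. Reserve for this wire one digit $\rho_i$ of each $x_{c_i}$, at a position beyond $t$, and put $\rho_0:=s(x_w)$. No digit is reserved twice. The number of wires does not depend on $t$ or on $k$.

Fix $\vartheta\in(0,1]$. Let $\hat\phi_v$ be obtained from $\phi_v$ by substituting, for each sign, the quantity $\vartheta^{-m}\rho_m$ of its wire. Define
$$k_v^{[t]}:=(\bar k_v+\hat\phi_v)\prod(1+\vartheta\rho_{i-1}\rho_i), \tag{10}$$
where the product runs over all wires and indices $i$ with $c_i=v$. For discrete $v$ the product is empty.

The function $k_v^{[t]}$ depends only on $x_v$ and on the parents of $v$ in $G$. Its first factor has depth $N$ in $x_v$. Each other factor involves $x_v$ only through its own reserved digit. All factors have $\lambda_v$-mean one, so $\int k_v^{[t]}\,d\lambda_v=1$.

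For part a), take $\vartheta=1$. The first factor in (10) is then a value of $k_v$, so $k^{[t]}$ is nonnegative and bounded uniformly in $t$.

For part b), first take $\vartheta$ so small that the products in (10) are uniformly close to one. We have $|\hat\phi_v|\le c(\vartheta)\|k-\bar k\|$, with $c(\vartheta)$ independent of $t$ and $k$. A sufficiently small $\delta$ therefore makes $k^{[t]}$ simple and $\varepsilon$-close to $\bar k$.

It remains to compare the laws. Since $A\subseteq D$, the product $\prod_{v\in V\setminus A}k_v^{[t]}$ contains all factors $1+\vartheta\rho_{i-1}\rho_i$ of every wire. Fix a wire. The rest of the product is affine in $\vartheta^{-m}\rho_m$ and does not involve $\rho_1,\dots,\rho_{m-1}$. For a fair sign $\rho_i$,
$$\mathbb E_{\rho_i}[1+\vartheta\rho_{i-1}\rho_i]=1,\qquad\mathbb E_{\rho_i}[\rho_i(1+\vartheta\rho_{i-1}\rho_i)]=\vartheta\rho_{i-1}.$$
Averaging over $\rho_m,\dots,\rho_1$ in this order thus removes the factors of the wire and replaces $\vartheta^{-m}\rho_m$ by $s(x_w)$. Doing this for all wires leaves $\prod_{v\in V\setminus A}k_v$. Events of depth $t$ involve no reserved digit, so the claim follows from (9). ∎

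#### 3.1.2 Compactness of the proxy model

We use the Aldous–Hoover theorem in the following form (Kallenberg, 2005, Corollary 7.23). Let $(R(i))_{i\in\mathbb N^L}$ be a random array in a standard Borel space whose law is invariant under separate permutations of each index. Then it has the law of
$$\big(\Phi\big((\xi^J_{i_J})_{J\subseteq L}\big)\big)_{i\in\mathbb N^L}$$
for a Borel map $\Phi$ and independent uniform variables $\xi^J_j$, where $J\subseteq L$ and $j\in\mathbb N^J$.

**Lemma 4.** For each discrete intervention, the set of pairs $(P_S,P_S^a)$ with $S$ an SC​M on $G^*$ is weakly compact. In particular, $\mathcal M(G^*)$ is weakly closed.

*Proof.* Let $L(v)$ and $D(v)$ be the hidden and the discrete parents of $v$ in $G^*$. There are no other parents. The response function
$$R_v:=\big(f_v(x,X_{L(v)})\big)_{x\in\mathcal X_{D(v)}}$$
takes values in a finite power of $\mathcal X_v$, which is compact.

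Under any discrete intervention, $X_V$ is a continuous function of $R=(R_v)_v$. Indeed, the finitely valued coordinates of $R$ determine $X_D$, which then selects one coordinate of $R_c$ for each $c\in C$. It therefore suffices to show that the laws of vectors $(r_v(U_{L(v)}))_v$, with Borel $r_v$ and independent uniform $U_\ell$, form a closed set.

Let the laws given by maps $r^{(j)}$ converge to $\nu$. Take independent uniform variables $U_\ell^1,U_\ell^2,\dots$ for each $\ell$, and form the arrays
$$R_v^{(j)}(i):=r_v^{(j)}\big((U_\ell^{i_\ell})_{\ell\in L(v)}\big),\qquad i\in\mathbb N^L .$$
By compactness, a subsequence converges in law to an array $R$. It inherits three properties:

- its law is invariant under separate permutations of the indices;
- $R_v(i)=R_v(i')$ almost surely whenever $i$ and $i'$ agree on $L(v)$;
- the diagonal entries $R(m,\dots,m)$, $m\in\mathbb N$, are i.i.d. with law $\nu$.

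Let $\Phi$ represent this array. Given $\xi^\emptyset$, the diagonal entries are i.i.d. By the third property and the law of large numbers, their conditional law is $\nu$ almost surely.

Apply the second property with $i=(1,\dots,1)$, and with $i'$ equal to $1$ on $L(v)$ and to $2$ elsewhere. It says that $\Phi_v$ is almost surely unchanged when all arguments $\xi^J$ with $J\not\subseteq L(v)$ are resampled. Hence $\Phi_v$ agrees almost everywhere with a function of $(\xi^J)_{J\subseteq L(v)}$. By Fubini's theorem we can fix a value of $\xi^\emptyset$ for which this holds for all $v$ and the conditional law is $\nu$.

Assign each nonempty $J\subseteq L$ to one of its elements, and let the new $U_\ell$ encode all $\xi^J$ assigned to $\ell$. These variables are independent, and $U_{L(v)}$ determines every $\xi^J$ with $\emptyset\ne J\subseteq L(v)$. So $\nu$ has the required form. ∎

#### 3.1.3 Proofs of Theorems 1 and 2

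*Proof of Theorem 2.* The statistic is continuous in the sample, so both decision regions are open. Under $P\in\mathcal M(G^*)$ it is at most $d(\hat P_n,P)$, and (8) gives the error bound.

If $Q\notin\mathcal M(G^*)$, then $\Delta:=d(Q,\mathcal M(G^*))>0$ by Lemma 4. Failure to reject implies $d(\hat P_n,Q)\ge\Delta-\tau_n$. By (8), this has probability at most $e^{-n\Delta^2}$ for large $n$. ∎

*Proof of Theorem 1.*

**1 ⟹ 2.** By Lemma 2, $Q$ is a weak limit of laws $P_k$ with $k$ a kernel system of finite depth on $G^*$. By Lemmas 3a) and 1a), each such $P_k$ is a weak limit of the laws $P_{k^{[t]}}\in\mathcal M_b(G)$.

**2 ⟹ 1.** By (7) and Lemma 4, $\mathcal M(G^*)$ is a closed set containing $\mathcal M(G)$.

**1 ⟺ 3.** Resampling the late digits of childless variables preserves $\mathcal M(G^*)$. Conversely, $[Q]_N\to Q$ weakly and $\mathcal M(G^*)$ is closed.

**1 ⟹ 4.** Let $s$ be the supremum in clause 4. For $k$ of finite depth on $G^*$, Lemmas 3a) and 1a) give
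$$P_k^n\varphi_n=\lim_tP_{k^{[t]}}^n\varphi_n\le s .$$
Since $Q$ has a density, Lemma 2 shows that it is a total variation limit of such $P_k$. Hence $Q^n\varphi_n\le s$.

**4 ⟹ 1.** If $Q\notin\mathcal M(G^*)$, the rejection region of Theorem 2 violates clause 4 for large $n$. ∎

#### 3.1.4 Proof of Theorem 3

*Proof.* By Theorem 1, clause 1 is equivalent to $\mathcal M_b(G)\subseteq\mathcal M(H^*)$. Taking closures, it is equivalent to $\mathcal M(G^*)\subseteq\mathcal M(H^*)$.

Since $D=\emptyset$, the graph $G^*$ has no edges between observed vertices. The children of a hidden vertex in $G^*$ are its observed descendants in $G$. Every observed vertex has a hidden parent, so $\mathcal K(G)$ consists of the subsets of these sets of children. The same holds for $H$.

**2 ⟹ 1.** Merge each hidden variable of $G^*$ into a hidden variable of $H^*$ with at least the same children.

**1 ⟹ 2.** Suppose $K\in\mathcal K(G)\setminus\mathcal K(H)$. Let $Q$ be the law under which the first digits of the variables in $K$ all equal one fair sign $\sigma$, and all other digits are independent and fair. Then $Q\in\mathcal M(G^*)$.

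Suppose an SCM on $H^*$ generates $Q$. Each of its hidden variables fails to be a parent of some member of $K$, so resampling that variable alone leaves $\sigma$ almost surely unchanged. Resampling them one after another shows that $\sigma$ almost surely equals an independent copy of itself. This is impossible, so $Q\notin\mathcal M(H^*)$.

For the last assertion, if $V\in\mathcal K(H)$, then $\mathcal M(H^*)$ contains every distribution. Otherwise it omits the law $Q$ above with $K=V$, which has a density. Apply Theorem 1. ∎

#### 3.1.5 Proofs of Theorem 4 and Corollary 5

*Proof of Theorem 4.* The sets
$$\{k\in\mathcal S:P_k^n\varphi_n\le\beta\text{ for all }n\ge m\},\qquad m\in\mathbb N,$$
are closed and cover $\mathcal S$. By the Baire category theorem, the set with some index $m$ contains a closed ball of radius $\varepsilon>0$ around a simple system $\bar k$. Let $N$ be at least the depth of $\bar k$, and let $\pi$ be as in the statement.

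By Lemma 2 there is a system $k^*$ on $G^*$ of finite depth, and of depth $N$ in its observed arguments, with $\pi(P_{k^*})\ne0$. For $s\in[0,1]$, let $k(s):=(1-s)\bar k+sk^*$. This is a kernel system on $G^+$, of a depth that does not depend on $s$. The function $s\mapsto\pi(P_{k(s)})$ is a polynomial that is nonzero at $s=1$. It is therefore nonzero for all sufficiently small $s>0$.

For such $s$, the law $Q:=P_{k(s)}$ lies in $\mathcal M(G^+)=\mathcal M(G^*)$ and has a positive density of depth $N$. If $s$ is small enough, Lemma 3b) simulates $k(s)$ by systems in the ball. Lemma 1a) then gives $Q^n\varphi_n\le\beta$ for all $n\ge m$. ∎

*Proof of Corollary 5.* Here $\mathcal M(G)$ is the set of laws that satisfy the global Markov property of $G$.

**3 ⟹ 2.** Every law in $\mathcal M(G^*)$ satisfies this property, so $\mathcal M(G^*)=\mathcal M(G)$ and Theorem 2 applies.

**2 ⟹ 1.** Immediate.

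**1 ⟹ 3.** Suppose a d-separation of $G$ fails in $G^*$. Every directed acyclic graph has a faithful distribution on any given finite state spaces with at least two elements (Meek, 1995). So the corresponding conditional independence fails for some law in $\mathcal M(G^*)$ with a density of depth $1$.

For densities of depth $N$, this independence is equivalent to the vanishing of finitely many quadratic polynomials in the cell probabilities. For every $N\geq1$, one of them does not vanish on $\mathcal M(G^*)$. Theorem 4 with $\alpha=0$ and $\beta=1/2$ now excludes a consistent test. ∎

## 4 The hardness of causal effect estimation

Fix a discrete intervention $X_A=a$ and a nonempty set of outcomes $Y\subseteq V\setminus A$. For $y\in Y$, let $h_y:\mathcal X_y\to[0,1]$ be continuous and nonconstant. We consider the causal effect
$$\psi(S):=P_S^ah,\qquad h(x):=\prod_{y\in Y}h_y(x_y).$$
This covers interventional means and joint interventional probabilities of discrete outcomes.

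Call two observed vertices *confounded* if they have a common hidden parent in $G^*$. The terms *connected* and *component* refer to this relation, restricted to the set in question. Let $Y^+$ be the set of observed vertices with a directed path to $Y$ in $G^*$ that avoids $A$. Paths of length zero are allowed.

**Definition 3.** A *hedge* in $G^*$ is a pair $F'\subsetneq F\subseteq V$ such that $F'$ is a component of $Y^+$, the set $F$ is connected, and every vertex of $F\setminus F'$ has a $G^*$-child in $F$.

The absence of a hedge is the classical criterion for identifiability of the effect of $A$ on $Y$, here applied to $G^*$. It can be checked in polynomial time (Shpitser and Pearl, 2006; Huang and Valtorta, 2006).

**Theorem 6.** The following are equivalent:

1. $G^*$ has no hedge;
2. for every $\alpha\in(0,1)$ there are confidence intervals for $\psi$ that, under every SCM on $G$ whose law has a positive density, have coverage at least $1-\alpha$ for all $n$ and length $O_P(n^{-1/2})$;
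3. there are estimators $\hat\psi_n$ and positive numbers $r_n\to0$ such that $\hat\psi_n-\psi(S)=O_P(r_n)$ under each regular SCM $S$ on $G$;
4. there are confidence intervals $I_n$ such that, under each regular SCM $S$ on $G$, the length of $I_n$ tends to zero in probability and
$$\liminf_nP_S^n\big(\psi(S)\in I_n\big)>1/2 .$$

Clauses 3 and 4 require no uniformity in $S$. Note also that continuous vertices outside $Y$ never belong to a hedge. Thus an effect admits inference exactly when it remains identifiable after the continuous covariates and mediators have been treated as unobserved.

The next theorem identifies the best possible confidence sets when no positivity is assumed. Let
$$\Theta^*(Q):=\{\psi(S):S\text{ is an SCM on }G^*\text{ with }P_S=Q\}$$
be the identified set in the proxy graph.

**Theorem 7.**

a) Suppose a confidence set $I_n$ has coverage at least $1-\alpha$ under every SCM on $G$ whose law has a bounded density. If $Q$ has a density, then $Q^n(\theta\in I_n)\ge1-\alpha$ for every $\theta\in\Theta^*(Q)$.

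b) The confidence sets
$$I_n^*:=\{\psi(S):S\text{ is an SCM on }G^*\text{ with }d(P_S,\hat P_n)\le\tau_n\}$$
have coverage at least $1-\alpha$, simultaneously for all $n$, under every SCM on $G$. Under every $Q\in\mathcal M(G^*)$, they converge almost surely to $\Theta^*(Q)$ in Hausdorff distance.

**Example 2.** In graphs (5) and (6), let $Z$ be continuous and the other variables binary. The proxy graph of (5) contains $X\to Y$ and $X\leftrightarrow Y$, which is a hedge. No estimator of the interventional mean of $Y$ has a rate, and $\Theta^*(Q)$ is the interval of Manski (1990), exactly as if $Z$ had not been measured.

The proxy graph of (6) is the front-door graph together with a childless proxy for $Z$. It has no hedge, so the rate $n^{-1/2}$ is attainable. If $M$ is continuous as well, the hedge reappears and no rate is attainable.

### 4.1 Proofs

The main step is to show that a hedge prevents identification near every member of $\mathcal S$.

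**Lemma 5.** Suppose $G^*$ has a hedge. Then there is a set of simple systems $k$, dense in $\mathcal S$, with the following property. For some $N$, there are kernel systems $k'$ of depth $N$ on $G^+$, arbitrarily close to $k$, with
$$P_{k'}=P_k\qquad\text{and}\qquad\psi(k')\ne\psi(k).$$

*Proof.* Let $F'\subsetneq F$ be the hedge. The set $F'$ does not meet $A$. The set $F$ does: otherwise every vertex of $F$ would have a directed path to $Y$ avoiding $A$, and $F$ would be a connected subset of $Y^+$ strictly containing a component.

*Step 1: choice of the dense set.* For each $v\in V$, choose a nonzero function $\chi_v(x_v)$ of finite depth and mean zero. For $y\in Y$, choose it with $\int\chi_yh_y\,d\lambda_y\ne0$. This is possible because $h_y$ is continuous and nonconstant.

Let $W$ be the set of observed vertices with a directed path to $Y$ in $G$ that avoids $A$. Since $A$ contains no continuous vertex, $F'\subseteq Y^+\subseteq W$. For each $w\in W\setminus Y$, choose a $G$-child $n(w)\in W$. For $v\in W$ put
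$$b_v:=\chi_v(x_v)\prod_{w:\,n(w)=v}\chi_w(x_w),$$
and for a kernel system $k$ on $G$ put
$$J(k):=\int h\prod_{v\in F'}b_v\prod_{v\in V\setminus(A\cup F')}k_v\;d\lambda_{L\cup(V\setminus A)},\qquad\text{evaluated at }x_A=a .$$

Take $k_v=1+sb_v$ for $v\in W\setminus F'$, and $k_v=1$ otherwise. Then $J(k)$ is a polynomial in $s$, in which the coefficient of $s^{|W\setminus F'|}$ is
$$\prod_{w\in W\setminus Y}\int\chi_w^2\,d\lambda_w\;\prod_{y\in Y}\int\chi_yh_y\,d\lambda_y\ne0 .$$
So $J$ is nonzero at some simple system. On the segment joining it to any other simple system, $J$ is a nonzero polynomial. Hence the simple systems with $J(k)\ne0$ are dense in $\mathcal S$. Fix one of them.

*Step 2: an identity.* Let $E:=F\setminus F'$. For each $w\in E$ choose a $G^*$-child $c(w)\in F$. Having a child in $G^*$, each such $w$ is discrete.

For $z\in\mathcal X_E$ and $v\in E$, choose $z_v'\ne z_v$. Define
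$$u_{v,z}:=\begin{cases}k_v(z_v,x_{\mathrm{pa}(v)})\big(\mathbf 1\{x_v=z_v\}-\mathbf 1\{x_v=z_v'\}\big)&\text{if }v\in E,\\ b_v&\text{if }v\in F',\end{cases}$$
and
$$e_{v,z}:=u_{v,z}\prod_{w\in E:\,c(w)=v}\mathbf 1\{x_w=z_w\}.$$
Each $e_{v,z}$ depends only on $x_v$ and the parents of $v$ in $G^+$, and has $\lambda_v$-mean zero. Moreover,
$$\prod_{v\in F}e_{v,z}=\mathbf 1\{x_E=z\}\prod_{v\in E}k_v\prod_{v\in F'}b_v .$$
Summing over $z$ gives
$$\sum_{z\in\mathcal X_E}\prod_{v\in F}e_{v,z}=\prod_{v\in E}k_v\prod_{v\in F'}b_v. \tag{11}$$

*Step 3: the perturbation.* Consider the indices $i\in\mathcal X_E\cup\{*\}$, with supports $F_z:=F$ and $F_*:=F'$. For each index $i$, choose a spanning tree of the confounding relation on $F_i$. Attach to each edge of each tree its own digit of a common hidden $G^*$-parent of the two endpoints. These digits are chosen beyond the depth of $k$.

For $v\in F_i$, let $\zeta_{v,i}$ be the product of the digits on the edges of tree $i$ that meet $v$. For $T\subseteq F_i$, averaging over these digits gives
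$$\mathbb E\prod_{v\in T}\zeta_{v,i}=\begin{cases}1&\text{if }T=\emptyset\text{ or }T=F_i,\\0&\text{otherwise,}\end{cases} \tag{12}$$
because in the second case some edge of the tree has exactly one endpoint in $T$.

Let $\gamma>0$. Choose numbers $\gamma_v$, for $v\in F'$, of equal absolute value and with product $-\gamma^{|F|}$. Define
$$k_v':=k_v+\mathbf 1\{v\in F\}\,\gamma\sum_z\zeta_{v,z}e_{v,z}+\mathbf 1\{v\in F'\}\,\gamma_v\zeta_{v,*}b_v .$$
For small $\gamma$ this is a kernel system on $G^+$. Its depth does not depend on $\gamma$, and it tends to $k$ as $\gamma\downarrow0$.

Expand $\prod_{v\in V}k_v'$ and average over the attached digits. In each term of the expansion, every vertex selects either $k_v$ or one index. By (12) and the independence of the trees' digits, a term survives only if each index is selected by no vertex or by its whole support. All supports contain the nonempty set $F'$, so at most one index occurs. The average is therefore
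$$\prod_{v\in V}k_v+\gamma^{|F|}\Big(\sum_z\prod_{v\in F}e_{v,z}\prod_{v\in V\setminus F}k_v-\prod_{v\in F'}b_v\prod_{v\in V\setminus F'}k_v\Big).$$
The bracket vanishes by (11). Hence $P_{k'}=P_k$.

Now expand $\prod_{v\in V\setminus A}k_v'$ in the same way. No index $z$ can be selected by its whole support, because $F$ meets $A$. The index $*$ still can. By (9),
$$\psi(k')=\psi(k)-\gamma^{|F|}J(k)\ne\psi(k).\qquad∎$$

*Proof of Theorem 6.*

**1 ⟹ 2 and 1 ⟹ 3.** Given an SCM on $G$ whose law has a positive density, pass to an SCM on $G^*$ by (7). Delete the continuous variables outside $Y$, and replace each continuous outcome $X_y$ by a Bernoulli variable with conditional mean $h_y(X_y)$. These vertices are childless. We thus obtain an SCM with finitely valued observed variables, indexed by $V':=D\cup Y$, and $\psi$ is a fixed linear function of the interventional law of its outcomes.

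The observed probabilities of this SCM have the form $p(z)=P_S\,g_z$, for known functions $g_z:\mathcal X\to[0,1]$. They are all positive, because the $h_y$ are continuous and nonconstant.

For $T\subseteq V'$, let $q_T(z)$ be the probability that the variables in $T$ equal $z_T$ when the others are set to $z_{V'\setminus T}$. Then $q_{V'}=p$ and $q_T\ge p>0$. Tian and Pearl (2002) prove two rules.

- If $T'\subseteq T$ contains all parents in $T$ of its members, then $q_{T'}$ is obtained by summing $q_T$ over $z_{T\setminus T'}$.
- The function $q_T$ is the product of the $q_{T'}$ over the components $T'$ of $T$. Each of these factors is a product of quotients of marginal sums of $q_T$.

Let $F'$ be a component of $Y^+$. Starting from $T=V'$, alternately replace $T$ by its component containing $F'$, and by the set of its vertices with a directed path within $T$ to $F'$. The process stabilises at a set $F\supseteq F'$. If $F\ne F'$, the pair is a hedge. So $F=F'$, and the two rules express $q_{F'}$ in terms of $p$.

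All observed parents of $Y^+$ lie in $Y^+\cup A$. Hence $q_{Y^+}=\prod_{F'}q_{F'}$, evaluated at $z_A=a$, is the interventional law of the variables in $Y^+$. It follows that $\psi=\Psi(p)$ for a fixed rational function $\Psi$ that is smooth on the open positive orthant.

Put $\hat p(z):=\hat P_ng_z$. By Hoeffding's inequality there is a $c=c(\alpha)$ such that the closed box $B_n$ with centre $\hat p$ and half-width $c/\sqrt n$ contains $p$ with probability at least $1-\alpha$. Let $I_n:=\Psi(B_n)$ if $B_n$ lies in the open positive orthant, and $I_n:=[0,1]$ otherwise. Since $\Psi$ is Lipschitz near $p$, this proves clause 2. The estimator $\Psi(\hat p)$, defined arbitrarily when $\hat p$ has a zero entry, proves clause 3 with $r_n=n^{-1/2}$.

**2 ⟹ 4.** Take $\alpha<1/2$.

**3 ⟹ 4.** Take $I_n:=[\hat\psi_n-\sqrt{r_n},\,\hat\psi_n+\sqrt{r_n}]$.

**4 ⟹ 1.** Suppose there is a hedge. The sets
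$$\mathcal S_m:=\Big\{k\in\mathcal S:P_k^n\big(\psi(k)\in I_n\big)\ge\tfrac12+\tfrac1m\text{ for all }n\ge m\Big\}$$
cover $\mathcal S$, and they are closed by Lemma 1b). By the Baire category theorem, some $\mathcal S_m$ has nonempty interior.

Choose $k$ in this interior as in Lemma 5. Then choose $k'$ so close to $k$ that the systems $k^{[t]}$ which simulate $k'$ in Lemma 3b) all lie in $\mathcal S_m$. By Lemma 1a),
$$P_{k^{[t]}}^n\to P_{k'}^n=P_k^n\quad\text{setwise}.$$
The same lemma, applied to the interventional laws, gives $\psi(k^{[t]})\to\psi(k')$.

By Lemma 1b), for every $n\ge m$, the interval $I_n$ contains $\psi(k')$ with $P_k^n$-probability at least $1/2+1/m$. The same bound holds for $\psi(k)$. With probability at least $2/m$ it therefore contains both of these distinct numbers. Its length does not tend to zero in probability under the regular system $k$, contradicting clause 4. ∎

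*Proof of Theorem 7.*

a) Let $k$ be a kernel system of finite depth on $G^*$. Lemma 3a) and both parts of Lemma 1 give $P_k^n(\psi(k)\in I_n)\ge1-\alpha$.

Now let $\theta=\psi(S)$, with $S$ an SCM on $G^*$ and $P_S=Q$. By Lemma 2 there is a sequence of such systems $k$ with $P_k\to Q$ in total variation and $P_k^a\to P_S^a$ weakly. Since $h$ is continuous, $\psi(k)\to\theta$ along this sequence. Apply Lemma 1b) once more.

b) By Lemma 4, the pairs $(P_S,\psi(S))$ with $S$ on $G^*$ form a compact set. So $I_n^*$ is closed, and $\operatorname{dist}(\theta,I_n^*)$ is lower semicontinuous in the sample. Coverage follows from (7) and (8).

Under $Q$, the Borel–Cantelli lemma and (8) give $d(\hat P_n,Q)\le\tau_n$ for all large $n$, almost surely. For such $n$,
$$\Theta^*(Q)\subseteq I_n^*\subseteq\{\psi(S):S\text{ is an SCM on }G^*\text{ with }d(P_S,Q)\le2\tau_n\}.$$
By compactness, the right-hand side converges to $\Theta^*(Q)$ in Hausdorff distance. ∎

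### 4.2 Related literature

Robins and Ritov (1997) established the difficulty of inference in graph (5) when the propensity score is unknown. Maclaren and Nicholson (2019) emphasise that identifiable causal quantities can be discontinuous functions of the observed law, and argue that estimability must be studied separately. Theorem 6 gives a necessary and sufficient graphical condition for it.

The identification rules are due to Tian and Pearl (2002). Their completeness was proved by Shpitser and Pearl (2006) and Huang and Valtorta (2006), who construct particular pairs of observationally equivalent SCMs. The signs on a spanning tree in Lemma 5 are in the spirit of the parity construction of Shpitser and Pearl (2006) and the perturbations of Evans (2018). The pointwise conclusion requires such pairs near every member of $\mathcal S$, and identity (11) supplies them.

## 5 Discussion

Without quantitative regularity assumptions, recording a continuous variable does not allow one to condition on it. For refuting a causal model and for bounding a causal effect, it is a hidden variable with a proxy. The proxy graph describes this loss exactly: whatever it retains can be used by a finite-precision test, and what it discards cannot be recovered by any uniformly valid measurable test from a distribution with a density.

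Several questions are not settled here. When discrete variables are present, Theorem 1 reduces the comparison of two graphs to a problem about finitely valued variables, but we give no combinatorial analogue of Theorem 3 for that problem. In graphs with hidden confounders, Theorem 4 decides pointwise testability for equality constraints only. We do not know whether a model can be consistently testable while differing from $\mathcal M(G^*)$ through inequalities alone. It would also be useful to extend the criteria to cyclic graphs, to selection bias, and to models in which some mechanisms are known or satisfy the equicontinuity condition of Boeken et al. (2026).
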